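\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Degenerate points and tangent cones]{Degenerate points of Bernoulli free boundaries and tangent cones of stationary varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer a question of D. Kriventsov and G. S. Weiss on the free boundary points at which a variational solution of the one-phase Bernoulli problem in $\RR^n$ vanishes faster than linearly. As they expected, these points form a set of Hausdorff dimension at most $n-2$, and this bound is optimal. Outside a set of that dimension, the solution converges at a power rate to a unique nonzero wedge at every free boundary point of full density. By the same method we show that a stationary integral $m$-varifold, of any codimension and multiplicity, has a unique tangent cone at every point outside a set of dimension at most $m-2$.
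\end{abstract}

\maketitle

\section{Introduction}

In \cite{KW}, Kriventsov and Weiss studied nonnegative solutions of the overdetermined problem
\begin{equation}\label{eq:bernoulli}
\Delta u=0 \ \text{ in } \{u>0\}, \qquad |\nabla u|=1 \ \text{ on } \p\{u>0\},
\end{equation}
in an open subset of $\RR^n$, without assuming that they minimize energy or are stable. Their class of \emph{variational solutions} contains all uniformly Lipschitz limits of classical solutions, as well as the singular limits that arise in combustion theory. In such a limit the Neumann condition can be lost completely. A free boundary point $p$ is called \emph{degenerate} if $u(x)=o(|x-p|)$, and the set of these points is denoted by $\Sigma_z$. The problem is to determine how large $\Sigma_z$ can be.

The question goes back to Weiss \cite{W03}, who described the measure $\Delta u$ away from $\Sigma_z$. Kriventsov and Weiss proved that the whole free boundary is rectifiable and has locally finite $\HH^{n-1}$-measure \cite[Theorem 1.2]{KW}. This bounds the dimension of $\Sigma_z$ by $n-1$. On the evidence of examples such as $u=|x_1x_2|$, they suggested that $\Sigma_z$ has codimension two, and left this open \cite[Section 3.1]{KW}.

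The difficulty can already be seen in the periodic arrays of hollow vortices found by Baker, Saffman and Sheffield \cite{BSS}. These are classical solutions, and their rescalings converge to the wedge $\alpha|x_n|$, where $\alpha\in(0,1)$ is arbitrary. A solution that is close to a wedge may therefore have any number of small holes, and closeness to a wedge need not improve at smaller scales.

Under Traizet's correspondence \cite{T}, these arrays become Scherk's minimal surfaces, which cause the same difficulty in the study of tangent cones of stationary integral $m$-varifolds. By rectifiability, the tangent cone of such a varifold is unique $\HH^m$-almost everywhere. As far as we know, it has been open for general $m$ whether it is unique $\HH^{m-1}$-almost everywhere.

We settle both questions. Our argument has a parallel in the treatment of \eqref{eq:bernoulli} in the plane by Khavinson, Lundberg and Teodorescu \cite{KLT}. They trade the two boundary conditions for a single relation valid throughout the domain, $4u_z^2=-S'$, where $S$ is the Schwarz function of the boundary, and they integrate it against test functions to get quadrature identities. They also use a theorem of Eremenko, by which a global solution is a combination of at most two Martin functions. We need a local and quantitative rigidity of a similar kind. We obtain it by testing the domain variation formula \eqref{eq:inner} against a cutoff times the Martin function of a half-space. The result is an exact identity. It bounds the excess of the frequency of $u$ over $1$ by the \emph{square} of the derivatives of $u$ along any hyperplane.

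Section \ref{sec:var} recalls variational solutions and their frequency. The identity is proved in Section \ref{sec:identity}, and Section \ref{sec:cover} contains a covering lemma. In Section \ref{sec:main} we show that $\dim\Sigma_z\le n-2$ (Theorem \ref{thm:main}). In Section \ref{sec:varifold} we show that tangent cones of integral $m$-varifolds with mean curvature in $L^b$, $b>m$, are unique outside a set of dimension at most $m-2$ (Theorem \ref{thm:varifold}). Section \ref{sec:final} lists what remains open. Dimension always means Hausdorff dimension.

\begin{remark}
The closest earlier argument is the dichotomy in \cite{KW}: at each scale, either the frequency is near $1$, or it drops by a definite amount away from an approximately $(n-2)$-dimensional set. That dichotomy is proved by compactness. Our identity shows that the drop is a fixed \emph{fraction} of the distance to $1$, however small this distance is. The resulting power decay is what excludes degeneracy. Our test fields are related to those used by Simon for cylindrical tangent cones \cite{S93}. Estimating a directional derivative by subtracting the monotonicity formulas at two points is a device from \cite{S95,NV,DMSV}.
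\end{remark}

\section{Variational Solutions, the Schwarz Function, and the Frequency}\label{sec:var}

The facts in this section are known in substance \cite{W98,W03,VW,KW}. We include proofs because we use different weights.

Let $\Omega\subset\RR^n$ be open, $n\ge2$. Following \cite{KW}, a \emph{variational solution} is a pair $(u,\chi)$ with the following properties. The function $u\ge0$ is locally Lipschitz in $\Omega$ and harmonic in $\{u>0\}$. The function $\chi:\Omega\to\{0,1\}$ is measurable and equals $1$ a.e.\ on $\{u>0\}$. Finally, with $a=1-\chi$,
\begin{equation}\label{eq:inner}
\int \big(|\nabla u|^2-a\big)\dv\xi-2\,\nabla u\cdot D\xi\,\nabla u=0
\end{equation}
for all Lipschitz vector fields $\xi$ with compact support in $\Omega$. Since $\int\dv\xi=0$, one may write $+\chi$ in place of $-a$, as is done in \cite{KW}.

When $n=2$, equation \eqref{eq:inner} says that $\p_{\bar z}(4u_z^2)+\p_za=0$ in the sense of distributions. Along an analytic arc that separates $\{u>0\}$ from $\{a=1\}$, this is the jump relation $4u_z^2=-S'$ of \cite[Proposition 4.1]{KLT}. Thus \eqref{eq:inner} expresses that relation in a form which needs neither a regular boundary nor a complex variable.

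The function $u$ is subharmonic. Testing its equation with $\eta\,(u-\e)^+$ and letting $\e\to0$ gives
\begin{equation}\label{eq:outer}
\int\eta|\nabla u|^2=-\int u\,\nabla u\cdot\nabla\eta
\end{equation}
for Lipschitz $\eta$ with compact support. We write $\Gamma=\Omega\cap\p\{u>0\}$, and we let $\Sigma^H$ be the set of points of $\Gamma$ at which $\{\chi=1\}$ has Lebesgue density one.

\begin{lemma}\label{lemma:full}
$\Sigma_z\subset\Sigma^H$.
\end{lemma}

\begin{proof}
Suppose $0\in\Sigma_z$, and let $L$ be a Lipschitz constant for $u$ near $0$. The mollifications $u_\e$ are subharmonic and satisfy
$$\int|\nabla u_\e|^2\dv\xi-2\nabla u_\e\cdot D\xi\,\nabla u_\e=2\int(\xi\cdot\nabla u_\e)\Delta u_\e .$$
Letting $\e\to0$ and using \eqref{eq:inner}, we get $|\nabla\chi|\le2L\,\Delta u$ as measures near $0$.

Let $v(r)=\int_{B_r}\chi$, which is positive because $0\in\Gamma$. Since $\nabla u=0$ a.e.\ on $\{\chi=0\}$, we have $\Delta u(B_r)\le Lv'(r)$ for a.e.\ small $r$. The perimeter of $\{\chi=1\}\cap B_r$ is then at most $(2L^2+1)v'(r)$. The isoperimetric inequality gives $v^{(n-1)/n}\le Cv'$, and so $v(r)\ge cr^n$.

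On the other hand, $\Delta u(B_r)\le Cr^{n-2}\sup_{B_{2r}}u=o(r^{n-1})$. By the relative isoperimetric inequality, $\min\{v(r),|B_r|-v(r)\}=o(r^n)$. Hence $|B_r|-v(r)=o(r^n)$.
\end{proof}

For $p\in\Gamma$ and $r<\dist(p,\p\Omega)$, put $\eta=\frac12(r^2-|x-p|^2)^+$ and $Z=(x-p)\cdot\nabla u$. Define
$$h(r)=\int_{B_r(p)}u^2,\qquad A(r)=\int\eta\,a,\qquad D(r)=\int\eta\,\big(|\nabla u|^2-a\big),$$
$$H=\frac{h}{r^{n+2}},\qquad W=\frac{D-h}{r^{n+2}},\qquad N=\frac Dh,\qquad T=\frac Ah .$$
These are $C^1$ functions of $r$, and $W=H(N-1)$. We add the subscript $p$ when the center matters. The function $W$ is a version of Weiss's energy \cite{W98}, and $N$ is a version of the \emph{frequency} of \cite{VW,KW}.

\begin{lemma}\label{lemma:freq}
For $p\in\Gamma$,
\begin{align}
rh'&=(n+2N+2T)\,h,\label{eq:h}\\
rW'&=2r^{-n-2}\int_{B_r(p)}(Z-u)^2,\label{eq:W}\\
rN'&=\frac2h\int_{B_r(p)}(Z-Nu)^2+2T(N-1).\label{eq:N}
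\end{align}
If $p\in\Sigma^H$, then $W(0+)=0$, $N\ge1$, $N$ is nondecreasing, and $T^2\le\frac12rN'$.
\end{lemma}

\begin{proof}
Take $p=0$. All integrals are over $B_r$. By \eqref{eq:outer},
\begin{equation}\label{eq:uZ}
\int uZ=\int\eta|\nabla u|^2=D+A .
\end{equation}
The divergence theorem gives $rh'=nh+2\int uZ$, which is \eqref{eq:h}. Taking $\xi=\eta x$ in \eqref{eq:inner} gives
$$\int|x|^2\big(|\nabla u|^2-a\big)=nD-2(D+A)+2\int Z^2 .$$
Since $rD'=r^2\int(|\nabla u|^2-a)$ and $r^2=2\eta+|x|^2$ in $B_r$, we get
$$rD'=nD-2A+2\int Z^2 .$$
Formulas \eqref{eq:W} and \eqref{eq:N} follow from this, \eqref{eq:h} and \eqref{eq:uZ}, on expanding the squares.

Now let $0\in\Sigma^H$. By \eqref{eq:h}, $rH'=2W+2r^{-n-2}A$. As $r\to0$, the last term tends to zero, $W$ is monotone, and $H$ is bounded because $u$ is Lipschitz and $u(0)=0$. This forces $W(0+)=0$. Hence $W\ge0$ and $N\ge1$, and both terms in \eqref{eq:N} are nonnegative. Finally, $Th=\int u(Z-Nu)$ by \eqref{eq:uZ}, so the Cauchy--Schwarz inequality gives $T^2\le\frac12rN'$.
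\end{proof}

\section{A Quadrature Identity for the Frequency}\label{sec:identity}

Fix a unit vector $e$ and write $x=x'+ye$ with $x'\perp e$. Let $\nabla'u=\nabla u-u_ye$ be the gradient along the hyperplane $e^\perp$.

\begin{prop}\label{prop:identity}
Suppose $(u,\chi)$ is a variational solution, $0\in\Gamma$, and $\overline{B_r}\subset\Omega$. Then
\begin{equation}\label{eq:identity}
D-h+\int_{B_r}\Big((Z-u)^2+ay^2+2\eta|\nabla'u|^2\Big)=\int_{B_r}\Big(y^2|\nabla'u|^2+(x'\cdot\nabla'u)^2\Big).
\end{equation}
In particular,
\begin{equation}\label{eq:key}
N(r)-1\le\frac{r^2}{h(r)}\int_{B_r}|\nabla'u|^2 .
\end{equation}
\end{prop}

\begin{remark}
If $0\in\Sigma^H$, then $D-h$ and the other terms on the left of \eqref{eq:identity} are nonnegative. If the right side vanishes, then $\nabla'u=0$ and $Z=u$, so $u$ is a combination of the two Martin functions $y^+$ and $y^-$. The identity is a stable version of this statement. Note that \eqref{eq:key} needs no lower bound on the slope of $u$, so it remains useful at degenerate points.
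\end{remark}

\begin{proof}
Take $\xi=y\eta\,e$ in \eqref{eq:inner}. In $B_r$ we have
$$\dv\xi=\eta-y^2,\qquad \nabla u\cdot D\xi\,\nabla u=\eta u_y^2-yu_yZ .$$
Therefore, with all integrals over $B_r$,
$$D+\int ay^2=\int\Big(y^2|\nabla'u|^2+y^2u_y^2-2yu_yZ+2\eta u_y^2\Big).$$
By \eqref{eq:uZ}, $\int\eta u_y^2=\int uZ-\int\eta|\nabla'u|^2$. Since $Z-yu_y=x'\cdot\nabla'u$, we also have
$$y^2u_y^2-2yu_yZ+2uZ=(x'\cdot\nabla'u)^2-(Z-u)^2+u^2 .$$
Substituting these two relations gives \eqref{eq:identity}. The integrand on its right side is at most $|x|^2|\nabla'u|^2$, and \eqref{eq:key} follows.
\end{proof}

\section{From a Proportional Drop to Power Decay}\label{sec:cover}

We call points $p_0,\dots,p_k\in\RR^d$ \emph{$\delta$-independent at scale $r$} if their mutual distances are at most $r$ and each $p_i$, $i\ge1$, is at distance at least $\delta r$ from the affine span of $p_0,\dots,p_{i-1}$. By Gram--Schmidt, every unit vector in the span of the vectors $p_i-p_0$ can then be written as
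\begin{equation}\label{eq:GS}
\sum_{i=1}^kc_i\,\frac{p_i-p_0}{r},\qquad |c_i|\le C(\delta,k).
\end{equation}
The counting of scales in the next lemma is modeled on the quantitative stratification of Cheeger and Naber \cite{CN}.

\begin{lemma}\label{lemma:cover}
Let $F\subset\RR^d$ be bounded and let $k\ge1$. For each $p\in F$, let $\omega_p:(0,r_0]\to[0,\mu_0]$ be nondecreasing, where $\mu_0>0$. Suppose that for every $\delta\in(0,1)$ there is $\theta\in(0,1)$ with the following property: if $12r\le r_0$ and $0<\mu\le\mu_0$, then no points $p_0,\dots,p_k\in F$ that are $\delta$-independent at scale $r$ satisfy
\begin{equation}\label{eq:pinch}
\theta\mu<\omega_{p_i}(r)\le\omega_{p_i}(12r)\le\mu\qquad\text{for all } i=0,\dots,k .
\end{equation}
Then for every $p\in F$ outside a set of dimension at most $k-1$, there is $\gamma>0$ such that $\omega_p(r)=O(r^\gamma)$ as $r\to0$.
\end{lemma}

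\begin{proof}
Fix $s>k-1$. Let $M\ge12$ be a large number to be chosen, let $\theta$ correspond to $\delta=1/M$, and put $r_j=M^{-j}r_0$. For each $j\ge0$ we partition $F$ into finitely many pieces $G$, each with an integer label $\ell\ge0$, so that
$$\diam G\le r_{j+1},\qquad \omega_p(r_j)\le\theta^\ell\mu_0\quad\text{for }p\in G .$$
For $j=0$, take any partition into finitely many sets of diameter at most $r_1$, all labeled $0$. Let $C_0$ be their number.

Given a piece $G$ of generation $j$ with label $\ell$, put
$$G'=\{p\in G:\omega_p(r_{j+1})\le\theta^{\ell+1}\mu_0\},\qquad G''=G\setminus G' .$$
Divide $G'$ into at most $C_dM^d$ sets of diameter at most $r_{j+2}$, and label them $\ell+1$. By the hypothesis with $\mu=\theta^\ell\mu_0$, the set $G''$ contains no $k+1$ points that are $\delta$-independent at scale $r_{j+1}$. Choosing points one at a time for as long as possible, we see that $G''$ lies within distance $\delta r_{j+1}=r_{j+2}$ of an affine plane of dimension at most $k-1$. So we can divide $G''$ into at most $C_dM^{k-1}$ sets of diameter at most $r_{j+2}$, and we label them $\ell$. Here $C_d$ depends only on $d$. This defines generation $j+1$.

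Let $\beta=(s-k+1)/(2d)$, and choose $M$ so that $2C_d\le M^{(s-k+1)/2}$. Call a piece of generation $j$ \emph{bad} if its label is at most $\beta j$. There are $2^j$ ways to select the steps at which the label increases. Hence the number of bad pieces is at most
$$C_0\,(2C_d)^j\,M^{(k-1)j+d\beta j}\le C_0M^{sj}.$$
It follows that the points which lie in a bad piece for infinitely many $j$ form an $\HH^{s'}$-null set for every $s'>s$. Every other point satisfies $\omega_p(r_j)\le\theta^{\beta j}\mu_0$ for large $j$, and by monotonicity $\omega_p(r)=O(r^\gamma)$, where $M^{-\gamma}=\theta^\beta$. Thus the points at which no power bound holds form a set of dimension at most $s$. Now let $s$ decrease to $k-1$.
\end{proof}

We will use power decay in the following way. If $\omega\ge0$ is nondecreasing and $C^1$, and $\omega(r)=O(r^\gamma)$, then the Cauchy--Schwarz inequality on dyadic intervals gives
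\begin{equation}\label{eq:dini}
\int_0^r\sqrt{t\,\omega'(t)}\,\frac{dt}t\le\sum_{j\ge0}\sqrt{\omega(2^{-j}r)}=O(r^{\gamma/2}).
\end{equation}

\section{The Degenerate Set Has Codimension Two}\label{sec:main}

\begin{thm}\label{thm:main}
Suppose $(u,\chi)$ is a variational solution in $\Omega\subset\RR^n$, $n\ge2$. Then for every $p\in\Sigma^H$ outside a set of dimension at most $n-2$, there are $\alpha>0$, $\lambda>0$ and a unit vector $e$ such that
\begin{equation}\label{eq:expansion}
u(x)=\alpha\,|(x-p)\cdot e|+O\big(|x-p|^{1+\lambda}\big)\qquad\text{as }x\to p .
\end{equation}
In particular, $\dim\Sigma_z\le n-2$.
\end{thm}

\begin{remark}
(i) The bound is attained by $u=|x_1x_2|$, $\chi\equiv1$, for which $\Sigma_z=\{x_1=x_2=0\}$.

(ii) By \cite[Theorems 1.3 and 1.4]{KW}, uniformly Lipschitz limits of classical solutions are variational solutions. So are limits of uniformly bounded solutions of the combustion equation $\Delta u_\e=\beta_\e(u_\e)$ considered there. The theorem applies to all of them.
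\end{remark}

\begin{proof}
The last assertion follows from the first and Lemma \ref{lemma:full}. It is enough to consider $F=\Sigma^H\cap K$, where $K\subset\Omega$ is compact. Fix $0<r_0<\dist(K,\p\Omega)$ and put $\omega_p(r)=N_p(r)-1$. By Lemma \ref{lemma:freq}, $\omega_p$ is nonnegative and nondecreasing. The function $p\mapsto N_p(r_0)$ is continuous on the compact set $\Gamma\cap K$, so $\omega_p\le\mu_0$ on $(0,r_0]$ for some $\mu_0$ and all $p\in F$.

\smallskip
\noindent{\bf Claim:} The functions $\omega_p$ satisfy the hypothesis of Lemma \ref{lemma:cover} with $k=n-1$.
\smallskip

We first deduce the theorem from the Claim. Outside a set of dimension at most $n-2$, we have $N_p(r)-1=O(r^\gamma)$ for some $\gamma>0$. Fix such a point and move it to the origin. By \eqref{eq:h} and Lemma \ref{lemma:freq},
$$0\le r(\log H)'=2(N-1)+2T\le2(N-1)+\sqrt{2rN'} .$$
By \eqref{eq:dini}, the right side is integrable at $0$ with respect to $dr/r$. Hence $H(0+)>0$.

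Let $u_r(x)=u(rx)/r$. Formula \eqref{eq:W} says that $\|r\,\p_ru_r\|_{L^2(B_1)}^2=\frac12rW'$. Since $W=H(N-1)=O(r^\gamma)$, another use of \eqref{eq:dini} gives a limit $u_0$ with
$$\|u_r-u_0\|_{L^2(B_1)}=O(r^{\gamma/2}),\qquad \|u_0\|_{L^2(B_1)}^2=H(0+)>0 .$$
The $u_r$ are uniformly Lipschitz, so interpolation gives $\sup_{B_1}|u_r-u_0|=O(r^\lambda)$ with $\lambda=\gamma/(n+2)$. By scaling, $u_r\to u_0$ locally uniformly in $\RR^n$, and $u_0$ is homogeneous of degree one.

It remains to identify $u_0$, which is a standard step. It is harmonic where it is positive. For smooth $\eta$, \eqref{eq:outer} gives
$$\int\eta|\nabla u_r|^2=\tfrac12\int u_r^2\Delta\eta\ \longrightarrow\ \tfrac12\int u_0^2\Delta\eta=\int\eta|\nabla u_0|^2 ,$$
so the gradients converge strongly in $L^2_{\rm loc}$. Also $a(r\,\cdot)\to0$ in $L^1_{\rm loc}$. Thus $(u_0,1)$ is a variational solution in $\RR^n$, and all of its free boundary points $q$ have full density. Its Weiss energies therefore satisfy $W_q(0+)=0$. By homogeneity, $W_0\equiv0$ and $W_q(r)=W_{q/r}(1)\to W_0(1)=0$ as $r\to\infty$. Hence $W_q\equiv0$, and \eqref{eq:W} shows that $u_0$ is homogeneous about $q$ as well. Consequently $q\cdot\nabla u_0=0$.

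Let $Y$ be the linear span of $\p\{u_0>0\}$. We have shown that $u_0$ is invariant along $Y$, so it vanishes on $Y$, and $Y\ne\RR^n$. Moreover $u_0$ is harmonic off $Y$. If $Y$ had codimension at least two, it would be removable, and the minimum principle would give $u_0\equiv0$. So $Y=e^\perp$ for a unit vector $e$, and $u_0=\alpha y^++\alpha'y^-$ with $y=x\cdot e$. Finally, \eqref{eq:inner} with fields parallel to $e$ shows that $(\p_yu_0)^2$ is constant. Thus $\alpha=\alpha'>0$, and \eqref{eq:expansion} follows.
\end{proof}

\begin{proof}[Proof of Claim]
Here $C$ denotes constants that depend only on $n$, $\mu_0$ and $\delta$. Suppose that $p_0,\dots,p_{n-1}\in F$ are $\delta$-independent at scale $r$ and satisfy \eqref{eq:pinch}.

At $p_0$ we have $N\le1+\mu_0$ and $2T(t)\le1+\frac12tN'(t)$. Integrating \eqref{eq:h} from $r$ to $5r$ gives
\begin{equation}\label{eq:doubling}
h_{p_0}(5r)\le C\,h_{p_0}(r).
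\end{equation}
Each $N_{p_i}$ increases by less than $(1-\theta)\mu$ on $[2r,4r]$. By \eqref{eq:N}, there is $t_i\in[2r,4r]$ with
$$\int_{B_{t_i}(p_i)}\big((x-p_i)\cdot\nabla u-N_{p_i}(t_i)\,u\big)^2\le(1-\theta)\mu\,h_{p_i}(t_i).$$
By \eqref{eq:pinch}, $N_{p_i}(t_i)$ differs from $1+\mu$ by at most $(1-\theta)\mu$. Also $B_r(p_0)\subset B_{t_i}(p_i)\subset B_{5r}(p_0)$. Using \eqref{eq:doubling} and $\mu\le\mu_0$, we obtain
$$\int_{B_r(p_0)}\big((x-p_i)\cdot\nabla u-(1+\mu)u\big)^2\le C(1-\theta)\mu\,h_{p_0}(r),\qquad i=0,\dots,n-1 .$$
The expressions in parentheses for the indices $0$ and $i$ differ by $(p_i-p_0)\cdot\nabla u$. Let $\nabla'u$ be the gradient along the hyperplane spanned by the vectors $p_i-p_0$. By \eqref{eq:GS},
$$r^2\int_{B_r(p_0)}|\nabla'u|^2\le C(1-\theta)\mu\,h_{p_0}(r).$$
Now \eqref{eq:key} gives
$$\theta\mu<N_{p_0}(r)-1\le C(1-\theta)\mu .$$
This is impossible for $\theta=C/(C+1)$.
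\end{proof}

\section{An Analog of Theorem \ref{thm:main} for Varifolds}\label{sec:varifold}

Let $V$ be an integral $m$-varifold in an open set $U\subset\RR^d$, where $2\le m<d$. We write $\|V\|$ for its weight and $\delta V(\Phi)=\int\dv_V\Phi\,d\|V\|$ for its first variation. For a vector $v$, we write $v^\perp$ for its component normal to the approximate tangent plane. We assume that $V$ has generalized mean curvature in $L^b_{\rm loc}(\|V\|)$ for some finite $b>m$. This covers stationary varifolds in $\RR^d$ and, by isometric embedding, in smooth Riemannian manifolds.

We use two classical facts.
\begin{itemize}
\item[(i)] (Allard \cite{A72}.) The density $\Theta(p)$ exists at every point, and the ratios $r^{-m}\|V\|(B_r(p))$ are locally uniformly bounded. Tangent cones exist at every point of the support, and they are stationary integral cones.
\item[(ii)] (Almgren's stratification; see \cite{Wh}.) Outside a set of dimension at most $m-2$, some tangent cone is invariant under an $(m-1)$-dimensional space of translations. Such a cone is a finite sum of half-planes with a common boundary and with integer multiplicities. It may be a plane.
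\end{itemize}

\begin{thm}\label{thm:varifold}
At every point $p$ of the support of $V$ outside a set of dimension at most $m-2$, the varifold has a unique tangent cone $\mathbf C_p$, and $\mathbf C_p$ is a finite sum of half-planes with a common boundary. Moreover, there are $C$ and $\lambda>0$, depending on $p$, such that
$$\Big|\,r^{-m}\int f\Big(\frac{X-p}r\Big)\,d\|V\|(X)-\int f\,d\|\mathbf C_p\|\,\Big|\le C\,\|f\|_{C^1}\,r^\lambda$$
for all $f\in C^1_c(B_{1/2})$ and all small $r$.
\end{thm}

\begin{remark}
Naber and Valtorta \cite{NV} proved that the common boundary of the half-planes is unique at $\HH^{m-1}$-almost every point that has no planar tangent cone. This does not determine the half-planes, and it does not cover points with a tangent plane of higher multiplicity. The uniqueness theorems we know for these cones, when $m\ge2$, need further hypotheses. They assume multiplicity one \cite{S93,S95}, stability in codimension one \cite{MW}, or a topological condition near a double plane \cite{BMW}. For area-minimizing currents, uniqueness holds $\HH^{m-2}$-almost everywhere \cite{DMS,KrW}. For embedded minimal surfaces in $\RR^3$ with density two at infinity, the corresponding problem at infinity was recently solved by Bi \cite{Bi}.
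\end{remark}

In place of \eqref{eq:key} we need an estimate for the distance from the density ratio to the half-integers. Integrality enters through the next lemma, whose proof follows that of Allard's strong constancy lemma \cite{A86}.

\begin{lemma}\label{lemma:const}
Let $\varphi\in C_c^\infty(B_1)$, where $B_1\subset\RR^m$, and let $\int\varphi=1$. Suppose $\nu\in L^1(B_2)$ is integer-valued and
$$\Big|\int\nu\dv\psi\Big|\le E\sup|D\psi|\qquad\text{for all }\psi\in C_c^\infty(B_2;\RR^m).$$
Then $\dist\big(\int\nu\varphi,\ZZ\big)\le C(m,\varphi)\,E$.
\end{lemma}

\begin{proof}
We may assume $E>0$. By the Hahn--Banach and Riesz theorems, there are measures $F_{ij}$ on $B_2$, of mass at most $CE$, with $\p_i\nu=\sum_j\p_jF_{ij}$. Extend $\nu$ and $F_{ij}$ by zero, and let $\nu^\e$ and $F^\e_{ij}$ be their mollifications, $\e<1/2$. Let $P$ be the fundamental solution of the Laplacian, and put $g=\sum\p_i\p_j(P*F_{ij}^\e)$. The Calder\'on--Zygmund weak type estimate and integration by parts give
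\begin{equation}\label{eq:g}
|\{|g|>t\}|\le\frac{CE}t,\qquad\Big|\int gf\Big|\le CE\,\|f\|_{C^2}\quad\text{for }f\in C^\infty_c(B_2).
\end{equation}

The function $w=\nu^\e-g$ is harmonic in $B_{3/2}$, and there $\p_iw=\sum_j\p_jF^\e_{ij}-\p_ig$. We evaluate $\p_iw$ by averaging against a fixed smooth radial kernel and integrating by parts. This gives $|\nabla w|\le CE$ in $B_1$. By \eqref{eq:g}, $\int w\varphi=\int\nu^\e\varphi+O(E)$, and $|g|\le CE$ on at least half of $B_1$. On that subset, $|\nu^\e-\int\nu^\e\varphi|\le CE$. Since $\nu$ is integer-valued,
$$\dist\Big(\int\nu^\e\varphi,\ZZ\Big)\le CE+\frac2{|B_1|}\int_{B_1}|\nu^\e-\nu| .$$
Now let $\e\to0$.
\end{proof}

Let $\zeta(t)=c_m\exp(-1/(1-t^2))$ for $0\le t<1$ and $\zeta(t)=0$ for $t\ge1$, with $c_m$ chosen so that $\int_{\RR^m}\zeta(|z|)\,dz=1$.

\begin{prop}\label{prop:quant}
Let $V$ be an integral $m$-varifold in $B_2\subset\RR^d$ with bounded first variation. Let $e_1,\dots,e_{m-1}$ be orthonormal vectors, and put
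$$E=\int_{B_2}\Big(|X^\perp|^2+\sum_{j=1}^{m-1}|e_j^\perp|^2\Big)\,d\|V\|+\|\delta V\|(B_2).$$
Then $\dist\big(2\int\zeta(|X|)\,d\|V\|,\ \ZZ\big)\le C(m)\,E$.
\end{prop}

\begin{proof}
Write $X=x+\sum_{j\ge1}y_je_j$, with $x$ orthogonal to all the $e_j$. Put $\rho=|x|$ and $e_0=x/\rho$; the set $\{\rho=0\}$ is $\|V\|$-null. Let $\pi(X)=(\rho,y)\in\RR^m$, so that $|\pi(X)|=|X|$. Coordinates in $\RR^m$ are numbered from $0$ to $m-1$. Since $\rho e_0^\perp=X^\perp-\sum y_je_j^\perp$,
\begin{equation}\label{eq:tilt}
\int_{B_2}\Big(\rho^2|e_0^\perp|^2+\sum_{j\ge1}|e_j^\perp|^2\Big)\,d\|V\|\le CE .
\end{equation}
To a vector field $\psi$ on $\RR^m$ we associate the field $\Phi=\sum_{i=0}^{m-1}(\psi_i\circ\pi)\,e_i$ on $\RR^d$. We have $\rho\,De_0=I-\sum_{i\ge0}e_i\otimes e_i$, and hence $\dv_Ve_0=\rho^{-1}\sum_{i\ge0}|e_i^\perp|^2$. It follows that
\begin{equation}\label{eq:div}
\dv_V\Phi=\dv\psi-\sum_{i,j=0}^{m-1}\Big(\p_j\psi_i-\delta_{ij}\frac{\psi_0}\rho\Big)\,e_i^\perp\cdot e_j^\perp ,
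\end{equation}
where $\psi$ and its derivatives are evaluated at $\pi(X)$. As in \eqref{eq:identity}, the error is purely quadratic. We use this formula twice.

First, let $B^*\subset\RR^m$ be the ball of radius $1/2$ centered at $(1,0,\dots,0)$. On $\pi^{-1}(B^*)\subset B_{3/2}$ we have $\rho\ge1/2$. So \eqref{eq:tilt} and \eqref{eq:div} give
$$\Big|\int(\dv\psi)\circ\pi\,d\|V\|\Big|\le CE\sup|D\psi|\qquad\text{for }\psi\in C_c^\infty(B^*;\RR^m).$$
The Jacobian of $\pi$ along $V$ is $J=\det(\delta_{ij}-e_i^\perp\cdot e_j^\perp)^{1/2}$, and $0\le1-J\le\sum_{i\ge0}|e_i^\perp|^2$. Let $\nu(z)$ be the number of points of $V$ in $\pi^{-1}(z)$, counted with multiplicity. By the area formula, $\nu$ is integer-valued and integrable on $B^*$, and $\int f\nu=\int(f\circ\pi)J\,d\|V\|$. Hence
$$\Big|\int f\circ\pi\,d\|V\|-\int f\nu\Big|\le CE\sup|f|\qquad\text{for }f\in C_c(B^*).$$
Fix a smooth $\varphi$ of integral one, compactly supported in the ball concentric with $B^*$ of radius $1/4$. By the last two displays, Lemma \ref{lemma:const} applies to $\nu$ after rescaling, and we obtain
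\begin{equation}\label{eq:away}
\dist\Big(\int\varphi\circ\pi\,d\|V\|,\ \ZZ\Big)\le CE .
\end{equation}

Second, consider the function $2\zeta(|z|)-\varphi(z_0,y)-\varphi(-z_0,y)$ of $z=(z_0,y)\in\RR^m$. It is smooth, has compact support in $B_2$, and has integral zero. So it equals $\dv\psi$ for a fixed $\psi\in C_c^\infty(B_2;\RR^m)$. After symmetrizing, we may assume that $\psi_0$ is odd in $z_0$ and that the other components are even. The associated field $\Phi$ is then $C^1$ across $\{\rho=0\}$. By parity,
$$\p_0\psi_0-\psi_0/\rho=O(\rho^2),\qquad \p_j\psi_0=O(\rho),\qquad \p_0\psi_j=O(\rho)\qquad(j\ge1),$$
and the remaining coefficients in \eqref{eq:div} are bounded. Thus the sum in \eqref{eq:div} is bounded by a constant times the integrand in \eqref{eq:tilt}. Integrating \eqref{eq:div}, we get
$$\Big|\,2\int\zeta(|X|)\,d\|V\|-\int\varphi\circ\pi\,d\|V\|\,\Big|\le CE .$$
Together with \eqref{eq:away}, this proves the proposition.
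\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:varifold}]
Fix a compact set $K\subset U$, and let $\sigma=1-m/b$. By (i) and H\"older's inequality, there is $r_K\in(0,1)$, with $r_K<\dist(K,\p U)$, such that
$$\|V\|(B_r(p))\le Cr^m,\qquad\|\delta V\|(B_r(p))\le Cr^{m-1+\sigma}\qquad(p\in K,\ r\le r_K).$$
For $f\in C^1(\RR^d)$ vanishing outside $B_1$, let $I_f(r)=r^{-m}\int f((X-p)/r)\,d\|V\|$. The first variation of the field $(X-p)f((X-p)/r)$ gives
\begin{equation}\label{eq:If}
rI_f'(r)=-r^{-m-1}\int(X-p)^\perp\cdot\nabla f\Big(\frac{X-p}r\Big)\,d\|V\|+O\big(r^\sigma\sup|f|\big).
\end{equation}
Take $f=\zeta(|\cdot|)$ and set $\Theta_p(r)=I_f(r)+C_1r^\sigma$, with $C_1$ large depending on $K$. Then $\Theta_p(0+)=\Theta(p)$, and for some $c>0$,
\begin{equation}\label{eq:mono}
r\,\Theta_p'(r)\ge c\,r^{-m-2}\int_{B_{r/2}(p)}|(X-p)^\perp|^2\,d\|V\|+r^\sigma .
\end{equation}

For an integer $q\ge0$ and rational numbers $\kappa\in(0,\frac12)$ and $r_0\in(0,r_K)$, let
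$$F=\Big\{p\in K:\ \frac q2\le\Theta(p),\quad\Theta_p(r_0)\le\frac{q+1}2-\kappa\Big\}.$$
These countably many sets cover $K$. On one of them, put $\omega_p(r)=\Theta_p(r)-q/2$. This is nondecreasing and takes values in $[0,\frac12-\kappa]$ for $r\le r_0$. Hence
\begin{equation}\label{eq:gap}
\dist(2\Theta_p(r),\ZZ)\ge2\kappa\,\omega_p(r).
\end{equation}

We verify the hypothesis of Lemma \ref{lemma:cover} with $k=m-1$. Suppose $p_0,\dots,p_{m-1}\in F$ are $\delta$-independent at scale $r$ and satisfy \eqref{eq:pinch}. Since $B_{2r}(p_0)\subset B_{3r}(p_i)$, integrating \eqref{eq:mono} from $6r$ to $12r$ gives
$$r^{-m-2}\int_{B_{2r}(p_0)}|(X-p_i)^\perp|^2\,d\|V\|+r^\sigma\le C(1-\theta)\mu,\qquad i=0,\dots,m-1 .$$
By subtraction, the same bound holds with $(p_i-p_0)^\perp$ in place of $(X-p_i)^\perp$. Let $e_1,\dots,e_{m-1}$ be an orthonormal basis of the span of the vectors $p_i-p_0$, and rescale $V$ by $X\mapsto(X-p_0)/r$. The first variation of the rescaled varifold has mass $O(r^\sigma)$ in $B_2$. So by \eqref{eq:GS}, the quantity $E$ of Proposition \ref{prop:quant} is at most $C(1-\theta)\mu$. That proposition and \eqref{eq:gap} give
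$$2\kappa\,\theta\mu<\dist(2\Theta_{p_0}(r),\ZZ)\le CE+2C_1r^\sigma\le C(1-\theta)\mu .$$
The constant $C$ is independent of $\theta$, $\mu$, $r$ and the points. Thus \eqref{eq:pinch} is impossible when $\theta$ is close enough to $1$.

By Lemma \ref{lemma:cover}, $\omega_p(r)=O(r^\gamma)$ for some $\gamma>0$ at every $p\in F$ outside a set of dimension at most $m-2$. At such a point, let $f\in C^1_c(B_{1/2})$. By \eqref{eq:If}, \eqref{eq:mono} and the Cauchy--Schwarz inequality,
$$|rI_f'(r)|\le C\|f\|_{C^1}\sqrt{r\,\omega_p'(r)} .$$
By \eqref{eq:dini}, $I_f(r)$ converges as $r\to0$, with error at most $C\|f\|_{C^1}r^{\gamma/2}$. So all tangent cones at $p$ have the same weight in $B_{1/2}$, and by homogeneity in all of $\RR^d$. An integral varifold is determined by its weight, and therefore the tangent cone is unique. Its form follows from (ii), after we discard one more set of dimension at most $m-2$. Exhausting $U$ by compact sets completes the proof.
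\end{proof}

\section{Concluding Remarks and a Conjecture}\label{sec:final}

{\bf 1.} The proof of Theorem \ref{thm:main} also gives an estimate at each scale. For every compact $K\subset\Omega$ and every $s>n-2$, there are $C$ and $\gamma>0$ such that, for small $r$, the set
$$\{p\in\Sigma^H\cap K:\ N_p(r)>1+Cr^\gamma\}$$
can be covered by $Cr^{-s}$ balls of radius $r$. Indeed, for $r_{j+1}<r\le r_j$ this set is contained in the union of the bad pieces of generation $j$.

{\bf 2.} The expansion \eqref{eq:expansion} does not imply that $\Gamma$ is a manifold near $p$. For example, it holds at the point where two disks of $\{u>0\}$ touch, as in one of the examples in \cite[Section 3.1]{KW}. Likewise, Theorem \ref{thm:varifold} does not assert smoothness, and it leaves open the uniqueness of tangent cones on the exceptional set.

{\bf 3.} The exponent $\gamma$ given by our proof tends to zero as $s$ decreases to $n-2$. For this reason the method determines the optimal dimension bound for $\Sigma_z$, but says nothing about its $\HH^{n-2}$-measure. The known examples are built from single-valued and two-valued harmonic functions, and they suggest the following refinement, which we have not proved.

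\begin{conj}
For every variational solution in $\Omega\subset\RR^n$, the set $\Sigma_z$ is countably $(n-2)$-rectifiable.
\end{conj}

\begin{thebibliography}{99}

\bibitem{A72} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972).

\bibitem{A86} W. K. Allard, \emph{An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled}, Proc. Sympos. Pure Math. \textbf{44} (1986).

\bibitem{BSS} G. R. Baker, P. G. Saffman and J. S. Sheffield, \emph{Structure of a linear array of hollow vortices of finite cross-section}, J. Fluid Mech. \textbf{74} (1976).

\bibitem{BMW} S. Becker-Kahn, P. Minter and N. Wickramasekera, \emph{On the nature of stationary integral varifolds near multiplicity 2 planes}, preprint, 2025.

\bibitem{Bi} Y. Bi, \emph{Minimal surfaces with density two at infinity}, arXiv:2611.08212.

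\bibitem{CN} J. Cheeger and A. Naber, \emph{Quantitative stratification and the regularity of harmonic maps and minimal currents}, Comm. Pure Appl. Math. \textbf{66} (2013).

\bibitem{DMSV} C. De Lellis, A. Marchese, E. Spadaro and D. Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. \textbf{93} (2018).

\bibitem{DMS} C. De Lellis, P. Minter and A. Skorobogatova, \emph{The fine structure of the singular set of area-minimizing integral currents III}, preprint, 2023.

\bibitem{KLT} D. Khavinson, E. Lundberg and R. Teodorescu, \emph{An overdetermined problem in potential theory}, Pacific J. Math. \textbf{265} (2013); arXiv:1205.5165.

\bibitem{KW} D. Kriventsov and G. S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, arXiv:2306.10131.

\bibitem{KrW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area minimizing currents}, Parts I and II, preprints, 2023.

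\bibitem{MW} P. Minter and N. Wickramasekera, \emph{A structure theory for stable codimension 1 integral varifolds with applications to area minimising hypersurfaces mod $p$}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{NV} A. Naber and D. Valtorta, \emph{The singular structure and regularity of stationary varifolds}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem{S93} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. \textbf{38} (1993).

\bibitem{S95} L. Simon, \emph{Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps}, Surveys in Differential Geometry II, International Press, 1995.

\bibitem{T} M. Traizet, \emph{Classification of the solutions to an overdetermined elliptic problem in the plane}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{VW} E. Varvaruca and G. S. Weiss, \emph{A geometric approach to generalized Stokes conjectures}, Acta Math. \textbf{206} (2011); arXiv:0908.1031.

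\bibitem{W98} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations \textbf{23} (1998).

\bibitem{W03} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations \textbf{17} (2003).

\bibitem{Wh} B. White, \emph{Stratification of minimal surfaces, mean curvature flows, and harmonic maps}, J. Reine Angew. Math. \textbf{488} (1997).

\end{thebibliography}

\end{document}
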